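\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\fD}{\mathfrak D}
\newcommand{\sa}{\mathsf a}
\newcommand{\sbb}{\mathsf b}
\newcommand{\scc}{\mathsf c}
\newcommand{\sd}{\mathsf d}
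\newcommand{\tC}{\widetilde C}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ran}{\operatorname{ran}}

\begin{document}

\title[Denjoy--Wolff points and polynomials in free variables]{Denjoy--Wolff points of noncommutative maps and the regularity of polynomials in free variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Denjoy--Wolff theorem for irreducible noncommutative self-maps of the unit ball of a finite-dimensional $C^*$-algebra. With one explicit exception, such a map has a unique Denjoy--Wolff point, which is either interior or unitary and depends continuously on the map. We apply this to subordination functions at real values of the spectral parameter. Let $p$ be a selfadjoint polynomial in two or more free variables whose laws are arbitrary measures with compact, infinite support. We show that, outside a finite set, the law of $p$ has a density that is locally H\"older continuous with the optimal exponent $1/3$. If $p$ is not composite, this density is real analytic wherever it is positive.
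\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to determine what happens to the fixed point of a noncommutative map as it reaches the boundary, and to use the answer in free probability. Noncommutative (nc) functions are functions of matrices of all sizes that respect direct sums and similarities \cite{KVV}. Popescu \cite{Po} proved a Wolff lemma for nc self-maps of the row ball. Belinschi and Shamovich \cite{BS} obtained the Denjoy--Wolff theorem for the row ball and for the maximal quantization of the Euclidean ball. Their argument needs a boundary without analytic discs. On matrix balls, whose boundaries have faces of every intermediate rank, they obtain a Wolff lemma, but there the iterates of a map without fixed points need not converge.

Matrix balls, or equivalently matrix half-planes, are the domains on which nc maps are iterated in free probability. The subordination functions of a sum of two free variables are Denjoy--Wolff points of self-maps of the half-plane \cite{BB}. From their boundary behaviour Belinschi \cite{B08,B14} deduced that a free additive convolution has no singular continuous part, and he established the analyticity and continuity properties of its density. The underlying fact is that the Denjoy--Wolff point depends continuously on the map \cite{He,BBH}. Building on Voiculescu's operator-valued subordination \cite{Vo}, Belinschi, Mai and Speicher \cite{BMS} expressed the law of \emph{any} polynomial in free variables through the fixed point of an nc map of a matrix half-plane. They suggested that the qualitative properties of these laws should follow from an analysis of this fixed point. The atoms are now understood \cite{SS,BBL,ACSY}, and the distribution function is H\"older continuous when the free Fisher information is finite \cite{BM}. Smoothness of the density is described in \cite{ACSY} as out of reach. It has been studied for special laws, such as semicircular ones \cite{Bi,SS,AEK}.

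Let $\fD$ be the nc unit ball of a finite-dimensional $C^*$-algebra $\cB$. In Section \ref{sec:maps} we call an nc self-map of $\fD$ \emph{irreducible} if it preserves no family of degenerate horoballs (Definition \ref{def:horoball}). The condition plays the role of irreducibility in Perron--Frobenius theory, and it is vacuous for the disc. Section \ref{sec:dw} shows that an irreducible map behaves like a self-map of the disc.

\begin{thmA}[Theorem \ref{thm:dw}]
Let $f$ be an irreducible nc self-map of $\fD$. Exactly one of the following holds.
\begin{itemize}
\item[(i)] $f$ has a unique fixed point $T\in\fD(1)$, and $1$ is not an eigenvalue of $f'(T)$.
\item[(ii)] The iterates of $f$ converge on every level to a unitary $T\in\cB$.
\item[(iii)] After conjugation by a M\"obius automorphism, $f(\zeta 1)=\zeta 1$ for all $|\zeta|<1$.
\end{itemize}
In cases \textup{(i)} and \textup{(ii)}, if nc self-maps $f_k$ converge pointwise to $f$ and have fixed points $T_k\in\fD(1)$, then $T_k\to T$.
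\end{thmA}

In Section \ref{sec:sub} we apply this theory to subordination in an arbitrary tracial free product. We find a dimension inequality that implies irreducibility and excludes case (iii). Section \ref{sec:poly} verifies the inequality for polynomials and proves our main result. A polynomial $p$ is \emph{composite} if $p=h(q)$ for an nc polynomial $q$ and a univariate polynomial $h$ of degree at least two.

\begin{thmB}[Theorem \ref{thm:poly}]
Let $y_1,\dots,y_d$ be free, bounded, selfadjoint variables with infinite spectra in a tracial $W^*$-probability space. Let $p$ be a selfadjoint nc polynomial in which at least two variables occur. There is a finite set $\Sigma\subset\R$ with the following properties.
\begin{itemize}
\item[(i)] The Cauchy transform of $p(y)$ extends continuously to $\R\setminus\Sigma$. On $\R\setminus\Sigma$ the law of $p(y)$ has a density $\rho$, which is locally H\"older continuous with exponent $1/3$.
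\item[(ii)] If $p$ is not composite, then $\rho^3$ is locally Lipschitz on $\R\setminus\Sigma$, and $\rho$ is real analytic at every point of $\R\setminus\Sigma$ where it is positive.
\end{itemize}
If the $y_j$ have no atoms, then $\Sigma$ depends only on $p$.
\end{thmB}

No regularity is assumed of the laws of the $y_j$, which may be purely atomic or singular continuous. The exponent $1/3$ is optimal, and the hypothesis on the spectra cannot be omitted (Remark \ref{rem:sharp}).

Several ingredients have antecedents. Taking weak limits of model vectors at a boundary point is the method of \cite{AMY}. The equality case of the Cauchy--Schwarz inequality in Lemma \ref{lem:pf} is familiar from \cite{EH,KS}. Our dimension inequality is modelled on King's stability \cite{Ki}. The passage from a bound of order $\rho^{-2}$ on the linearized equation to the exponent $1/3$ follows \cite{Bi,AEK}. Section \ref{sec:poly} relies on Vol\v{c}i\v{c}'s free Bertini theorem \cite{Vol}.

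\section{Noncommutative maps of matrix balls}\label{sec:maps}

Let $\cB=\bigoplus_i M_{N_i}$ act on $\C^N=\bigoplus_i\C^{N_i}$. Let $\fD=\bigsqcup_n\fD(n)$, where $\fD(n)$ is the open unit ball of $M_n(\cB)$. We identify $T\in\cB$ with its ampliations. \emph{In this section and the next, vector spaces are direct sums indexed by $i$, and all subspaces and linear maps are required to respect this decomposition.} Thus $\cB$ is the algebra of all linear maps of $\C^N$.

\begin{defn}\label{def:horoball}
Let $V\subset\C^N$ be a nonzero subspace, $T\in\cB$ a contraction, and $Y$ a positive invertible operator on $V$. For $S\in\fD(n)$ let $Q(S)$ be the compression of $(S-T)^*(1-SS^*)^{-1}(S-T)$ to $V\otimes\C^n$. The sets $\{S\in\fD\mid Q(S)\le tY\}$, $t>0$, form a \emph{family of horoballs}. The family is \emph{degenerate} if $V\ne\C^N$. An nc self-map of $\fD$ is \emph{irreducible} if there is no degenerate family each of whose members it maps into itself.
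\end{defn}

\begin{example}
For $V=\C^N$ and $T$ unitary these sets are the analogs of the horospheres of \cite{Po,BS}. If $\cB=\C$, every map is irreducible. If $g$ is a hyperbolic automorphism of the disc, the map $(S_1,S_2)\mapsto(g(S_1),-S_2)$ of the nc bidisc is not irreducible, and it satisfies none of the alternatives of Theorem A.
\end{example}

Let $\cH=(\cH_{ik})$ be a family of Hilbert spaces. For $X=\bigoplus X_k$, let $X\otimes\cH$ be the space whose $i$-th summand is $\bigoplus_k X_k\otimes\cH_{ik}$. We write $g$ for $g\otimes1$. A \emph{colligation} is a contraction $\cU=\left(\begin{smallmatrix}\sa&\sbb\\ \scc&\sd\end{smallmatrix}\right)$ on $\C^N\oplus(\C^N\otimes\cH)$. It defines
\[
f(S)=\sa+\sbb S(1-\sd S)^{-1}\scc,\qquad C(S)=(1-\sd S)^{-1}\scc,\qquad \tC(S)=\sbb(1-S\sd)^{-1},
\]
and $f$ is called its \emph{transfer function}. By the realization theorem \cite{AM,BMV}, applied to each summand of $\cB$, every nc self-map of $\fD$ is the transfer function of a unitary colligation.

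Equip $W=\C^N\oplus\C^N$ with the form $[(u,v),(u',v')]=\langle u,u'\rangle-\langle v,v'\rangle$, and extend the form to $W\otimes\cH$. A nonnegative subspace of $W$ is the graph of a contraction defined on a subspace of $\C^N$. Those of dimension $N$ are the graphs $\Gamma(T)$ of the contractions $T\in\cB$. The form-preserving maps of $W$ act on these graphs as the M\"obius automorphisms. We encode $\cU$ by the linear relation
\[
\cG=\{(w,\Psi)\in W\times(W\otimes\cH)\mid w=(u,v),\ \Psi=(\xi,\zeta),\ \cU(u\oplus\zeta)=v\oplus\xi\}.
\]
If $\|S\|<1$, the pairs in $\cG$ with $\Psi\in\Gamma(S)\otimes\cH$ are those with $v=f(S)u$ and $\xi=C(S)u$. If $\|\cU\|\le t\le1$, then
\begin{equation}\label{eq:contract}
[\Psi,\Psi]\le t^2\|u\|^2-\|v\|^2\le t^2[w,w]\quad\text{on }\cG.
\end{equation}
In particular $\|f\|\le t$. If $\cU$ is unitary, then
\begin{equation}\label{eq:conserve}
[\Psi,\Psi']=[w,w']\quad\text{for all }(w,\Psi),(w',\Psi')\in\cG.
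\end{equation}

\begin{defn}\label{def:wolff}
A \emph{Wolff subspace} of $\cU$ is a nonzero nonnegative subspace $\cK\subset W$ that admits a Hilbert norm $|\cdot|$ and a contraction $C\colon\cK\to\cK\otimes\cH$ with $(w,Cw)\in\cG$ for all $w\in\cK$. If $\Gamma(T)$ is a Wolff subspace, we call $T$ a \emph{Wolff point}. The colligation is \emph{irreducible} if all its Wolff subspaces have dimension $N$. It is \emph{neutral} if there are a form-preserving map $\iota$ of $W$ and a contraction $C\colon\C^N\to\C^N\otimes\cH$ with $(\iota(u,v),\iota(Cu,Cv))\in\cG$ for all $u,v$.
\end{defn}

By \eqref{eq:contract}, a strict contraction is a Wolff point if and only if it is a fixed point of $f$, and then we use the norm $[w,w]^{1/2}$. In the neutral case every $\iota\Gamma(\zeta1)$, $|\zeta|\le1$, is a Wolff subspace. We say that $C\colon X\to X\otimes\cH$ is \emph{irreducible} if no subspace $0\ne X'\ne X$ satisfies $CX'\subset X'\otimes\cH$. If $\cU$ is irreducible, so is the contraction attached to each Wolff subspace.

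\begin{lem}\label{lem:horoball}
Every unitary realization of an irreducible map is irreducible.
\end{lem}
\begin{proof}
Let $\{(u,Tu)\mid u\in V\}$ be a Wolff subspace, with $T\in\cB$ a contraction. In the coordinate $u$, its norm is given by some $Y$, and we have $C^*YC\le Y$, $\sa+\sbb TC=T$ and $\scc+\sd TC=C$ on $V$. The last equation gives $(S-T)C=S\scc-(1-S\sd)TC$. Hence $f(S)-T=\tC(S)(S-T)C$ on $V$. Since $\cU$ is unitary, $1-f(S)f(S)^*=\tC(S)(1-SS^*)\tC(S)^*$, and so
\[
\tC(S)^*(1-f(S)f(S)^*)^{-1}\tC(S)\le(1-SS^*)^{-1}.
\]
Therefore $Q(f(S))\le C^*Q(S)C$. The horoballs are invariant, which forces $V=\C^N$.
\end{proof}

We need the following facts from Perron--Frobenius theory.

\begin{lem}\label{lem:pf}
Let $X$ be a finite-dimensional Hilbert space, let $C\colon X\to X\otimes\cH$ be an irreducible contraction, and set $\Phi(q)=C^*qC$.
\begin{itemize}
\item[(i)] There are a state $\varphi$ and $0\le\theta\le1$ with $\varphi\circ\Phi=\theta\varphi$. Every state with $\varphi\circ\Phi\le\varphi$ is faithful.
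\item[(ii)] For every nonzero $q\ge0$, the operator $\sum_{j=0}^{\dim X}\Phi^j(q)$ is invertible.
\item[(iii)] Let $C_1\colon X_1\to X_1\otimes\cH$ be a contraction and let $0\ne g=C_1^*gC$. Then $g$ is a multiple of an isometry and $C_1g=gC$. Moreover, every fixed point of $\Phi$ is a scalar.
\end{itemize}
\end{lem}
\begin{proof}
The existence in (i) is the Krein--Rutman theorem, and the support of a state with $\varphi\circ\Phi\le\varphi$ is invariant under $C$. For (ii), the spaces $\bigcap_{j\le k}\ker\Phi^j(q)$ decrease strictly until they reach an invariant subspace.

For (iii), assume $\|g\|=1$ and let $X'=\ker(1-g^*g)\neq0$. For $w\in X'$,
\[
|w|=|C_1^*gCw|\le|gCw|\le|Cw|\le|w|.
\]
Hence $Cw\in X'\otimes\cH$ and $gCw=C_1C_1^*gCw=C_1gw$. By irreducibility $X'=X$. If $\Phi(g)=g\neq0$, the same chain shows that $C$ is an isometry. For an eigenvalue $\mu$ of $g$, the operator $g-\mu$ is then a singular fixed point of $\Phi$, so it is zero.
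\end{proof}

\section{A noncommutative Denjoy--Wolff theorem}\label{sec:dw}

The first lemma says that Wolff points approach the boundary at the same rate in all directions.

\begin{lem}\label{lem:compact}
Let $\cU_k\to\cU$ in norm, where $\cU$ is irreducible. Let $T_k$ be a Wolff point of $\cU_k$, with norm and contraction given in the coordinate $u$ by $Y_k$ and $C_k$. Suppose that $T_k\to T$. Then $\|Y_k\|\|Y_k^{-1}\|$ and $\|C_k\|$ are bounded, and $T$ is a Wolff point of $\cU$.
\end{lem}
\begin{proof}
Normalize so that $\|Y_k^{-1}\|=1$. Pass to any subsequence along which $Y_k^{-1}\to P\ne0$ and the contractions $Y_k^{1/2}C_kY_k^{-1/2}$ converge weakly to some $C_0$. Give $V=\ran P$ the norm $|P^{1/2}x|=\|x\|$, $x\in V$. For $x\in V$ put $u_k=Y_k^{-1/2}x$. Then $u_k\to u=P^{1/2}x$, and $C_ku_k$ converges weakly to $Cu:=P^{1/2}C_0x$. This defines a contraction $C\colon V\to V\otimes\cH$. Passing to the limit in
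\[
\cU_k(u_k\oplus T_kC_ku_k)=T_ku_k\oplus C_ku_k
\]
shows that the graph of $T|_V$ is a Wolff subspace of $\cU$. Hence $P$ is invertible, and all the assertions follow.
\end{proof}

\begin{lem}\label{lem:copy}
Let $\cU$ be unitary, irreducible and not neutral. Let $\cL$ be a Wolff subspace with contraction $C$. If a linear map $D\colon\cL\to W$ satisfies $(Dw,DCw)\in\cG$ for all $w\in\cL$, then $D$ is a multiple of the inclusion.
\end{lem}
\begin{proof}
Define $\iota\colon\cL\oplus\cL\to W$ by $\iota(w,w')=w+Dw'$. By \eqref{eq:conserve}, each of the four entries of the pulled-back form is represented by a fixed point of $\Phi$. By Lemma \ref{lem:pf}(iii), this form is therefore the tensor product of the inner product of $\cL$ with a Hermitian $2\times2$ matrix $h$, and $h_{11}\ge0$.

If $h$ is indefinite, then $\iota$ is bijective, and diagonalizing $h$ shows that $\cU$ is neutral. If $h\ge0$, then $\ran\iota$ is nonnegative and so equals $\cL$. If $h\le0$, then $h_{11}=h_{12}=0$, so $D\cL\subset\cL^\perp=\cL$. Thus $D\cL\subset\cL$. Let $\mu$ be an eigenvalue of $D$, and give $\cK=(D-\mu)\cL$ the quotient norm. For $w\perp\ker(D-\mu)$, the rule $(D-\mu)w\mapsto(D-\mu)Cw$ is a contraction as in Definition \ref{def:wolff}. Since $\dim\cK<N$, we conclude that $\cK=0$.
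\end{proof}

\begin{prop}\label{prop:unique}
Let $\cU$ be unitary, irreducible and not neutral. Then $\cU$ has exactly one Wolff point $T$, and $T$ is either a strict contraction or a unitary. If $\cU_k\to\cU$ in norm and $T_k$ is a Wolff point of $\cU_k$, then $T_k\to T$.
\end{prop}
\begin{proof}
For $t<1$, the transfer function of $t\cU$ has a fixed point by the Earle--Hamilton theorem. Letting $t\to1$ in Lemma \ref{lem:compact} gives a Wolff point $T$. By \eqref{eq:conserve}, the null space of the form on $\cL=\Gamma(T)$ is invariant under $C$. It is therefore $0$ or $\cL$, that is, $T$ is strict or unitary.

Let $\cL'$ be another Wolff subspace, with contraction $C'$. If $[\cL',\cL]=0$, then $\cL+\cL'$ is nonnegative and $\cL'=\cL$. Otherwise \eqref{eq:conserve} shows that the pairing is represented by a nonzero $g\colon\cL'\to\cL$ with $g=C^*gC'$. By Lemma \ref{lem:pf}(iii), $Cg=gC'$. By Lemma \ref{lem:copy}, $g$ is a multiple of the inclusion of $\cL'$, and again $\cL'=\cL$. The last assertion follows from uniqueness and Lemma \ref{lem:compact}.
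\end{proof}

The next estimate is the source of the exponent $1/3$.

\begin{prop}\label{prop:derivative}
Let $\cU$ be unitary, irreducible and not neutral. There are a neighbourhood of $\cU$ and a constant $K$ with the following property. Let $f$ be the transfer function of a unitary colligation in this neighbourhood, let $T\in\fD(1)$ be a fixed point of $f$, and put $\delta=\|1-T^*T\|$. Then
\[
\|C(T)\|\le K,\qquad\|\tC(T)\|\le K,\qquad\|(1-f'(T))^{-1}\|\le K\delta^{-2}.
\]
\end{prop}
\begin{proof}
It suffices to prove these bounds along a sequence of unitary colligations $\cU_k\to\cU$ with fixed points $T_k$, and we may pass to subsequences. Put $\cL_k=\Gamma(T_k)$ and $\cL_k^\perp=\{(T_k^*v,v)\}$. By Lemma \ref{lem:compact}, all eigenvalues of $1-T_k^*T_k$ are comparable to $\delta_k$. Hence the norms $|w|^2=\pm[w,w]/\delta_k$ on $\cL_k$ and $\cL_k^\perp$ are uniformly equivalent to the Euclidean norm. From now on, adjoints of maps between these spaces refer to these norms.

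Let $C_k$ be the map of $\cL_k$ given by $C(T_k)$ in the coordinate $u$. Let $C_k^\perp$ be the map of $\cL_k^\perp$ given in the coordinate $v$ by $(1-\sd_k^*T_k^*)^{-1}\sbb_k^*$, the Euclidean adjoint of $\tC(T_k)$. The adjoint colligation $\cU_k^*=\cU_k^{-1}$ has the fixed point $T_k^*$, so $(w,C_k^\perp w)\in\cG_k$ for $w\in\cL_k^\perp$. By \eqref{eq:conserve}, both maps are isometries. This gives the first two bounds.

We have $f_k'(T_k)Z=\tC(T_k)ZC(T_k)$. Under the substitution $g=(1-T_kT_k^*)^{-1}Z$, this operator becomes $g\mapsto(C_k^\perp)^*gC_k$, acting on maps $g\colon\cL_k\to\cL_k^\perp$. If the third bound fails, there are thus $g_k$ of norm one with
\[
\varepsilon_k=\|g_k-(C_k^\perp)^*g_kC_k\|=o(\delta_k^2).
\]
Put $X_k=g_kC_k-C_k^\perp g_k$ and $\Phi_k(q)=C_k^*qC_k$. Then
\[
X_k^*X_k=\Phi_k(g_k^*g_k)-g_k^*g_k+O(\varepsilon_k).
\]
Let $\varphi_k$ be a $\Phi_k$-invariant state, so that $\varphi_k(X_k^*X_k)=O(\varepsilon_k)$. We may assume that $\cL_k\to\cL$ together with their norms, that $\varphi_k\to\varphi$, and that $C_k\to C$ weakly. Then $\cL$ is a Wolff subspace of $\cU$ with contraction $C$. By weak lower semicontinuity $\varphi\circ\Phi\le\varphi$, so $\varphi$ is faithful by Lemma \ref{lem:pf}(i). Hence $\|X_k\|=o(\delta_k)$.

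Regard $g_k$ as a map into $W$ with its Euclidean norm. Let $\theta_k=\|g_k-\mu_k\|$ be its distance from the multiples of the inclusion of $\cL_k$. If $|w|=|g_kw|=1$, then $[(g_k-\mu_k)w,g_kw]=-\delta_k$. So $\delta_k=O(\theta_k)$. The maps $D_k=(g_k-\mu_k)/\theta_k$ satisfy
\[
(D_kw,\ D_kC_kw-X_kw/\theta_k)\in\cG_k,\qquad w\in\cL_k.
\]
A limit point $D$ of the $D_k$ therefore satisfies $(Dw,DCw)\in\cG$, and it has distance one from the multiples of the inclusion. This contradicts Lemma \ref{lem:copy}.
\end{proof}

\begin{prop}\label{prop:iterates}
Let $\cU$ be a unitary irreducible realization of an nc self-map $f$ with no fixed point in $\fD(1)$. Then the iterates of $f$ converge on every level to the Wolff point $T$.
\end{prop}
\begin{proof}
The colligation is not neutral, and $T$ is unitary. Choose new coordinates $(\psi,\chi)$ on $W$ in which the quadratic form is $\im\langle\chi,\psi\rangle$, $\Gamma(T)=\{\psi=0\}$, and the Wolff norm is Euclidean. Points of $\fD(1)$ become graphs $\chi=Z\psi$ with $\im Z>0$. Let $Z_n$ be an orbit. We must show that $Z_n^{-1}\to0$.

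There are maps $C_n$ with $((\psi,Z_{n+1}\psi),(C_n\psi,Z_nC_n\psi))\in\cG$. By \eqref{eq:conserve},
\begin{equation}\label{eq:orbit}
C^*C_n=1,\qquad Z_{n+1}-Z_{m+1}^*=C_m^*(Z_n-Z_m^*)C_n.
\end{equation}
Put $Y_n=\im Z_n$, $q_n=Y_n^{-1}$ and $\Delta_n=Y_n^{1/2}C_nq_{n+1}-q_n^{1/2}C$. Then \eqref{eq:orbit} gives
\[
\Delta_n^*\Delta_n=\Phi(q_n)-q_{n+1}.
\]
With $\varphi,\theta$ as in Lemma \ref{lem:pf}(i), we get $\varphi(q_{n+1})\le\theta\varphi(q_n)$. If $\varphi(q_n)\to0$, we are done, since $\|Z_n^{-1}\|\le\|q_n\|$.

Suppose that $\varphi(q_n)$ has a positive limit. Then $\theta=1$, $C$ is an isometry, $q_n$ is bounded, and $\sum\|\Delta_n\|^2<\infty$. The Kobayashi distance between $Z_n$ and $Z_{n+1}$ is bounded. Hence $q_{n+1}\le Kq_n$ and $\|Z_{n+1}-Z_n\|\le K\|Y_n\|$ for some $K$. Since
\[
\sum_{j\le N}q_{n+j}=\sum_{j\le N}\Phi^j(q_n)+o(1),
\]
Lemma \ref{lem:pf}(ii) shows that $q_n$ is bounded below. So $Y_n$ and $Z_{n+1}-Z_n$ are bounded. Next,
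\[
\varphi\big(|q_nC-C\Phi(q_n)|^2\big)=\varphi(q_n^2)-\varphi(q_{n+1}^2)+O(\|\Delta_n\|^2)
\]
is summable, so $q_nC-Cq_{n+1}\to0$. Together with $\Delta_n\to0$, this yields $C_n\to C$ in norm.

The orbits of a fixed-point free self-map of a bounded convex domain leave every compact set \cite[Theorem 2.4.20]{Ab}. Thus $\|Z_n\|\to\infty$. Let $Z$ be a limit point of $Z_n/\|Z_n\|$. Dividing \eqref{eq:orbit} by $\|Z_n\|$ gives $Z=C_m^*ZC$ for every $m$, and hence $Z=\Phi(Z)$. By Lemma \ref{lem:pf}(iii), $Z$ is a nonzero scalar. Therefore $Z_n^{-1}\to0$.

On a higher level, every limit of a subsequence of iterates takes the unitary value $T$ at the ampliations of points of $\fD(1)$. By the maximum principle it is constant.
\end{proof}

\begin{thm}\label{thm:dw}
Theorem A holds.
\end{thm}
\begin{proof}
The three cases are mutually exclusive. Take a unitary realization of $f$, which is irreducible by Lemma \ref{lem:horoball}. If it is neutral, then (iii) holds. Otherwise Propositions \ref{prop:unique}, \ref{prop:derivative} and \ref{prop:iterates} give (i) or (ii).

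For the last assertion, take unitary realizations $\cU_k$ of the $f_k$ and a free ultrafilter. The ultraproduct $\cU$ of the $\cU_k$ is a unitary realization of $f$. It is irreducible and not neutral, and by the above its Wolff point is $T$. The proof of Lemma \ref{lem:compact} applies with $C_0$ the ultraproduct of the contractions $Y_k^{1/2}C_kY_k^{-1/2}$. So $T_k\to T$ along every free ultrafilter.
\end{proof}

\section{Subordination at the boundary}\label{sec:sub}

Let $M$ be a von Neumann algebra with a faithful normal tracial state $\tau$, generated by free subalgebras $M_1,\dots,M_d$, $d\ge2$. Let $\cH_j=L^2(M_j)\ominus\C$, and let $\mathbb E_j$ be the conditional expectation onto $M_j$, applied entrywise. Fix a decomposition $\C^n=\bigoplus_{j=1}^d\C^{n_j}$. A \emph{system} is a tuple $V=(V_0,V_1,\dots,V_d)$, where $V_0$ is a scalar $n\times n$ matrix and $V_j$ is an $n_j\times n_j$ matrix over $M_j$. It is called unitary or (strictly) contractive if all its members are. Put $\widehat V=V_1\oplus\dots\oplus V_d$ and, when the inverse exists,
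\[
R_j(V)=\mathbb E_j\big[\big((1-V_0\widehat V)^{-1}\big)_{jj}\big].
\]

A contractive system defines a colligation over $\cB=\bigoplus_j(M_{n_j}\oplus M_{n_j})$, whose elements we write as $(S_j,S_j')_j$. The new value of $S_j'$ is the transfer function of $V_j$, acting on $\C^{n_j}\oplus(\C^{n_j}\otimes\cH_j)$, evaluated at $S_j$. The new value of $S_j$ is the transfer function of $V_0$, acting on $\C^{n_j}\oplus\bigoplus_{i\ne j}\C^{n_i}$, evaluated at $\bigoplus_{i\ne j}S_i'$.

Let us spell out what a Wolff subspace is here. Let $W_j=\C^{n_j}\oplus\C^{n_j}$, with coordinates $(\alpha,\beta)$, and set
\[
\cG_j=\{(\alpha,V_j\alpha)\}\subset W_j\otimes L^2(M_j),\qquad\cG_0=\{(V_0\beta,\beta)\}\subset\textstyle\bigoplus_jW_j.
\]
A Wolff subspace consists of subspaces $\cK_j,\cK_j'\subset W_j$ of dimension at most $n_j$, with norms $|\cdot|$ and $|\cdot|'$. It comes with contractions $C_j\colon\cK_j'\to\cK_j\otimes\cH_j$ and $C_j'\colon\cK_j\to\bigoplus_{i\ne j}\cK_i'$ such that
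\begin{equation}\label{eq:link}
w+C_jw\in\cG_j\quad(w\in\cK_j'),\qquad w+C_j'w\in\cG_0\quad(w\in\cK_j).
\end{equation}
For a Wolff point, $\cK_j=\{(S_j\beta,\beta)\}$ and $\cK_j'=\{(\alpha,S_j'\alpha)\}$. In that case, if $w=(u,S_j'u)$ and $w+C_jw=(\alpha,V_j\alpha)$, then
\begin{equation}\label{eq:L2}
(1-S_jV_j)\alpha=(1-S_jS_j')u.
\end{equation}

The following is a form of the subordination theorem \cite{Vo,BMS}. We include a proof that fits our notation.

\begin{lem}\label{lem:sub}
If $V$ is strictly contractive, its colligation has a unique fixed point $(S_j,S_j')_j\in\fD(1)$, and $R_j(V)=(1-S_jV_j)^{-1}$.
\end{lem}
\begin{proof}
The fixed point is provided by the Earle--Hamilton theorem. By \eqref{eq:contract}, the maps $C_j$ and $C_j'$ are strict contractions. Fix $u\in\C^{n_j}$. We solve $\alpha=V_0\beta+u$, $\beta=\widehat V\alpha$ in $\C^n\otimes L^2(M)$. Choose orthonormal bases of the $\cH_i$, whose elements we call letters of type $i$. Let $w_{\omega,i}\in W_i$ be the coefficients of $(\alpha,\beta)$ at the reduced word $\omega$. The second equation says that $w_{\omega,i}+\sum_\xi w_{\xi\omega,i}\otimes\xi\in\cG_i$ whenever $\omega$ does not begin with type $i$, where $\xi$ runs over the letters of type $i$.

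Put $S'=\bigoplus S_i'$, $\alpha_\emptyset=(1-V_0S')^{-1}u$ and $\beta_\emptyset=S'\alpha_\emptyset$. Proceed by induction on the length. If $\omega$ does not begin with type $i$, then $w_{\omega,i}\in\cK_i'$, and we define the $w_{\xi\omega,i}\in\cK_i$ to be the coefficients of $C_iw_{\omega,i}$. We then set $(w_{\xi\omega,l})_{l\ne i}=C_i'w_{\xi\omega,i}$. By strict contractivity the coefficients are square summable, and by \eqref{eq:link} they solve the equations.

By the definition of $S_j$, we have $\alpha_{\emptyset,j}=S_j\beta_{\emptyset,j}+u$. Also $\alpha_{\xi,j}=S_j\beta_{\xi,j}$ for letters $\xi$ of type $j$. Thus $\mathbb E_j\alpha_j=S_j\mathbb E_j\beta_j+u=S_jV_j\mathbb E_j\alpha_j+u$.
\end{proof}

For a subspace $E_j\subset W_j$, let $m_j(E_j)$ be the von Neumann dimension of the right $M_j$-module $\cG_j\cap(E_j\otimes L^2(M_j))$. For $E=\bigoplus E_j$, put $m_0(E)=\dim(\cG_0\cap E)$.

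\begin{defn}
A unitary system is \emph{stable} if
\[
m_0(E)+\sum_{j=1}^dm_j(E_j)<\dim E
\]
for every $E=\bigoplus E_j$ other than $0$ and $\bigoplus W_j$.
\end{defn}

Dimensions of kernels are upper semicontinuous and Grassmannians are compact. Hence stability is an open condition in the norm topology.

\begin{example}
Let $d=2$ and $n_1=n_2=1$, let $V_0$ be the flip, and let $V_1,V_2$ be unitaries with laws $\mu_1,\mu_2$. Stability says that $\mu_1(\{\zeta\})+\mu_2(\{\bar\zeta\})<1$ for all $\zeta$. This is the multiplicative form of the condition on atoms in \cite{B14}.
\end{example}

\begin{lem}\label{lem:stable}
The colligation of a stable system is irreducible and not neutral. At each Wolff point, every $1-S_jS_j'$ is invertible.
\end{lem}
\begin{proof}
Given a Wolff subspace, put $E_j=\cK_j+\cK_j'$ and $\cK'=\bigoplus\cK_j'$. By \eqref{eq:link}, the quotient map from $\cG_j\cap(E_j\otimes L^2(M_j))$ to $(E_j/\cK_j)\otimes L^2(M_j)$ has all constant vectors in its range, so its range is dense. Likewise $\cG_0\cap E$ maps onto $E/\cK'$. Therefore
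\[
m_j(E_j)=m_j(\cK_j)+\dim E_j-\dim\cK_j,\qquad m_0(E)=m_0(\cK')+\dim E-\dim\cK'.
\]
Adding these equations, we obtain
\begin{equation}\label{eq:count}
m_0(E)+\sum_jm_j(E_j)-\dim E=m_0(\cK')+\sum_jm_j(\cK_j)-\sum_j\dim(\cK_j\cap\cK_j').
\end{equation}

Choose a basis of each $\cK_j\cap\cK_j'$ that is orthogonal for both norms, and let $w$ be one of its vectors. The vector $w+C_jw$ lies in $\cG_j\cap(\cK_j\otimes L^2(M_j))$. Its squared norm is at most $|w|^2+|w|'^2$, and its inner product with $w$ is $|w|^2$. So the orthogonal projection of $w/|w|$ onto this module has squared norm at least $|w|^2/(|w|^2+|w|'^2)$. In the same way, using $w+C_j'w$, the projection of $w/|w|'$ onto $\cG_0\cap\cK'$ has squared norm at least $|w|'^2/(|w|^2+|w|'^2)$. The two bounds add up to one. Since dimension is the trace of the projection, the right side of \eqref{eq:count} is nonnegative. By stability, $E_j=W_j$ for all $j$. Thus $\cK_j$ and $\cK_j'$ have dimension $n_j$ and are transversal. This proves irreducibility and the last assertion.

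If the colligation were neutral, there would be Wolff points $(S_j(\zeta),S_j'(\zeta))_j$, continuous for $|\zeta|\le1$, holomorphic and strict for $|\zeta|<1$, and unitary for $|\zeta|=1$. The matrix function $\re(1-S_1S_1')^{-1}-\frac12$ would be continuous on the closed disc, harmonic and positive definite inside, and zero on the circle. This is impossible.
\end{proof}

\begin{thm}\label{thm:sub}
Let $U$ be a stable system.
\begin{itemize}
\item[(i)] Its colligation has a unique Wolff point $T=(S_j,S_j')_j$, which is strict or unitary. The operator $1-S_jU_j$ has an inverse in $L^2$, and $R_j(V)\to(1-S_jU_j)^{-1}$ weakly in $L^2$ as $V\to U$ through strictly contractive systems.
\item[(ii)] If $\|T\|<1$, then $R_j$ continues holomorphically from the strictly contractive systems to a neighbourhood of $U$.
\item[(iii)] There is a constant $K$ such that the following holds at every unitary system near $U$ whose Wolff point $T'$ is strict. The continuation satisfies $\|R_j\|_2\le K$, and its derivative, as a map into $L^1$, has norm at most $K\|1-T'^*T'\|^{-2}$.
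\end{itemize}
\end{thm}
\begin{proof}
By Lemma \ref{lem:stable} and Proposition \ref{prop:unique}, $T$ is unique, and the fixed points of nearby contractive systems converge to it. For these fixed points, the maps $C_j$ are bounded by Lemma \ref{lem:compact}, and the matrices $(1-S_jS_j')^{-1}$ are bounded by Lemma \ref{lem:stable}. By \eqref{eq:L2}, the operators $(1-S_jV_j)^{-1}$ are bounded in $L^2$. Every weak limit is a right inverse of $1-S_jU_j$. In the algebra of operators affiliated with a finite von Neumann algebra, one-sided inverses are two-sided and unique. With Lemma \ref{lem:sub}, this proves (i).

If $\|T\|<1$, the transfer function is jointly holomorphic in the system and the point near $(U,T)$. By Proposition \ref{prop:derivative}, the implicit function theorem applies and gives (ii).

For (iii), the derivative of $f(T')$ with respect to the colligation, in the direction $\dot\cU$, is
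\[
\begin{pmatrix}1&\tC(T')T'\end{pmatrix}\dot\cU\begin{pmatrix}1\\T'C(T')\end{pmatrix}.
\]
By Proposition \ref{prop:derivative}, the derivative of the fixed point is $O(\|1-T'^*T'\|^{-2})$. Finally, $\dot R_j=R_j(\dot S_jV_j+S_j\dot V_j)R_j$, and $\|R_j\|_2$ is bounded by the first paragraph.
\end{proof}

\section{Application to polynomials in free variables}\label{sec:poly}

Let $F=\C\langle x_1,\dots,x_d\rangle$, and let $F_k$ be the space of polynomials of degree at most $k$. Let $p\in F$ be selfadjoint of degree $m$. Discarding the variables that do not occur, we assume that $d\ge2$ and that every $x_j$ occurs in $p$. Let $y_j$ be as in Theorem B, let $\mu_j$ be its law, and put $M_j=W^*(y_j)=L^\infty(\mu_j)$ and $G(z)=\tau((z-p(y))^{-1})$. Until Theorem \ref{thm:poly}, we fix a real $\lambda\ne p(0)$ such that $p-\lambda$ is not a product of two nonconstant polynomials.

The next lemma is essentially contained in the theory of minimal realizations \cite{HMV,HKV}.

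\begin{lem}\label{lem:linear}
There are $N\le\dim F_{m-1}$, Hermitian $N\times N$ matrices $J,A_1,\dots,A_d$ with $J$ invertible, and a vector $v\in\C^N$, such that the following hold.
\begin{itemize}
\item[(i)] Put $\Lambda_z(x)=J+(z-\lambda)vv^*-\sum A_jx_j$. For a tuple $x$ in any unital algebra, if $z-p(x)$ is invertible, then so is $\Lambda_z(x)$, and $v^*\Lambda_z(x)^{-1}v=(z-p(x))^{-1}$.
\item[(ii)] We have $v\in\ran A_j$ for some $j$.
\item[(iii)] The matrices $J^{-1}A_j$ have no common invariant subspace other than $0$ and $\C^N$.
\end{itemize}
\end{lem}
\begin{proof}
For a formal power series $g$, define $L_jg$ by $g=g(0)+\sum(L_jg)x_j$. Then $L_j(gh)=gL_jh+(L_jg)h(0)$. For a word $\omega$, let $L^\omega$ be the corresponding product of the $L_j$. Let $r=(\lambda-p)^{-1}=\sum r_\omega\omega$. Since $L_jr=rL_jp/(\lambda-p(0))$, the span $\cS$ of the series $L^\omega r$ lies in $rF_{m-1}$. The Hankel form $\langle L^\omega r,L^{\omega'}r\rangle=r_{\omega'^*\omega}$ is Hermitian and nondegenerate on $\cS$, and the $L_j$ are symmetric for it. Identify $\cS$ with $\C^N$. Let $J$ be the Gram matrix, $A_j=JL_j$ and $\Lambda=\Lambda_\lambda$, and let $J^{-1}v$ be the coordinate vector of $r$. The series with coordinate vector $u$ is then $v^*\Lambda^{-1}Ju$. Hence $v^*\Lambda^{-1}=rs$, where $s$ is a row over $F_{m-1}$ with $sv=1$.

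The vectors $v_\omega=JL^\omega J^{-1}v$ span $\C^N$. Applying $L^\omega$ entrywise to $\Lambda^{-1}v=s^*r$ shows that $\Lambda^{-1}v_\omega-s^*rsv_\omega$ is a polynomial. So $P=\Lambda^{-1}-s^*rs$ is a selfadjoint polynomial matrix with $Pv=0$. We thus have the polynomial identities
\[
\Lambda_zs^*=v(z-p),\qquad\Lambda_zP=1-vs.
\]
Together with their adjoints, they show that $s^*(z-p)^{-1}s+P$ is the inverse of $\Lambda_z$. This proves (i). Comparing, in the first identity, the coefficients of a word of $p$ of length $m$ proves (ii).

Let $0\ne\cS'\subset\cS$ be invariant, with basis $g_i=ra_i$. Let $\mathfrak a$ be the right ideal generated by $\lambda-p$ and the $a_i$. Multiplying $g_i=g_i(0)+\sum(L_jg_i)x_j$ on the left by $\lambda-p$ shows that $a_i\equiv(\lambda-p)g_i(0)$ modulo $\sum_j\mathfrak ax_j$. So $\mathfrak a/\sum_j\mathfrak ax_j$ has dimension at most one. Right ideals of $F$ are free \cite{Co}, and hence $\mathfrak a=cF$ for some $c$. This $c$ is a left factor of $\lambda-p$, and $\deg c\le\deg a_1<m$. So $c$ is a scalar and $r\in F+\cS'F$. It follows that $L^\omega r\in\cS'$ for all long words, so the $L_j$ are jointly nilpotent on $\cS/\cS'$. By symmetry, they are jointly nilpotent on the orthogonal complement of $\cS'$ for the Hankel form. If $\cS'\ne\cS$, this complement contains a nonzero series killed by all the $L_j$, that is, a constant. But $1\notin rF_{m-1}$.
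\end{proof}

Relabel so that $v\in\ran A_1$. Write $A_j=B_j\epsilon_jB_j^*$, where $B_j\colon\C^{k_j}\to\C^N$ is injective and $\epsilon_j$ is a selfadjoint unitary. By (i), $k_j\ge1$. Put $B=(B_1,\dots,B_d)$, $\epsilon=\bigoplus\epsilon_j$ and $H=B^*J^{-1}B$. Write $v=B\eta$ with $\eta\in\C^{k_1}$. With $X=\bigoplus\epsilon_jx_j-(z-\lambda)\eta\eta^*$, we have $\Lambda_z=J-BXB^*$. So whenever $z-p$ is invertible, $1-XH$ is invertible and
\begin{equation}\label{eq:resolvent}
(z-p)^{-1}=\eta^*H(1-XH)^{-1}\eta.
\end{equation}
Lemma \ref{lem:linear}(iii) has the following consequence.
\begin{itemize}
\item[$(*)$] If $\Pi=\bigoplus\Pi_j$, with $\Pi_j\subset\C^{k_j}$, is invariant under $\epsilon H$, then $\Pi$ is zero or the whole space.
\end{itemize}
Indeed, $J^{-1}B\Pi$ is invariant under every $J^{-1}A_j$. If it is zero, then $\Pi=0$. If it is $\C^N$, then $\Pi\supset\epsilon B^*\C^N$, which projects onto each $\C^{k_j}$.

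We now eliminate the directions in which one variable does not interact with the others. Let $Q_j\colon\C^{n_j}\to\C^{k_j}$ be an isometry onto $\sum_{i\ne j}\ran H_{ji}$. By $(*)$, $n_j\ge1$. With $Q=\bigoplus Q_j$ we can write $H=\bigoplus H_{jj}+QH'Q^*$, where $H'$ is Hermitian with zero diagonal blocks. By construction, $H'$ is injective on each $\C^{n_j}$, and $\sum_i\ran H'_{ji}=\C^{n_j}$. Consider the equations
\begin{equation}\label{eq:vertex}
\chi=X\psi+e\eta,\qquad\psi=\textstyle\big(\bigoplus H_{jj}\big)\chi+Q\phi,\qquad\sigma=Q^*\chi,\qquad o=\eta^*\psi,
\end{equation}
and put $\alpha=\phi+i\sigma$ and $\beta=\phi-i\sigma$. These equations decouple over $j$, and $z$, $e$, $o$ concern only $j=1$. For real scalar values $x_j=t_j$, every solution satisfies
\begin{equation}\label{eq:energy}
\|\alpha_1\|^2-\|\beta_1\|^2=4(\im z)|o|^2+4\im(\bar eo),\qquad\|\alpha_j\|=\|\beta_j\|\quad(j\ne1),
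\end{equation}
because $\im\langle\phi_j,\sigma_j\rangle=\im\langle\psi_j,\chi_j\rangle$.

Put $H_*=\bigoplus H_{jj}-iQQ^*$. Given $\alpha$ and $e$, the equations amount to $(1-XH_*)\chi=XQ\alpha+e\eta$. We claim that the block diagonal matrix $1-XH_*$ is invertible for $z=\lambda$ and all real $t$. A vector $\chi\in\C^{k_j}$ in its kernel gives a solution with $\alpha=0$ and $e=0$. By \eqref{eq:energy}, $\beta=0$, so $\phi=\sigma=0$. Thus $H_{ij}\chi=0$ for $i\ne j$, and $\chi=t_j\epsilon_jH_{jj}\chi$. Then $\C\chi$ is invariant under $\epsilon H$, and $\chi=0$ by $(*)$.

Consequently, for $z$ in a disc around $\lambda$ and $t_j$ in the spectrum of $y_j$, we can solve \eqref{eq:vertex} in the form
\[
\beta_1=V_1\alpha_1+\gamma_1e,\qquad\beta_j=V_j\alpha_j\quad(j\ne1),\qquad o=\gamma_0e+\gamma_2\alpha_1.
\]
The coefficients in the $j$-th block are continuous in $t_j$ and holomorphic in $z$. Put $V_0=(H'+i)(H'-i)^{-1}$ and substitute $y_j$ for $t_j$. This gives a holomorphic family of systems $V(z)$. By \eqref{eq:energy}, $V(z)$ is contractive for $\im z\ge0$ and unitary for real $z$. We shrink the disc so that $V_1(z)$ is invertible in it.

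With $Z=(1-XH_*)^{-1}X$ we have $\widehat V=1-2iQ^*ZQ$, and therefore
\begin{align*}
1-V_0\widehat V&=-2i(H'-i)^{-1}\big(1-(H'+i)Q^*ZQ\big),\\
1-XH&=(1-XH_*)\big(1-ZQ(H'+i)Q^*\big).
\end{align*}
Hence $1-V_0\widehat V$ is invertible whenever $z-p$ is. The equation $\alpha=V_0\beta$ is equivalent to $\phi=H'\sigma$, and it turns \eqref{eq:vertex} into $\psi=H\chi$, $\chi=X\psi+e\eta$. Take $e=1$ and use \eqref{eq:resolvent} together with $(1-V_0\widehat V)^{-1}V_0=((1-V_0\widehat V)^{-1}-1)\widehat V^{-1}$. For $\im z>0$ we obtain
\begin{equation}\label{eq:G}
G(z)=\tau\big(\gamma_0+\gamma_2(R_1(V(z))-1)V_1^{-1}\gamma_1\big).
\end{equation}

Let $N_0=\dim F_{m-1}$ and $\mu=\mu_1\otimes\dots\otimes\mu_d$, and set
\[
\kappa=\prod_{j=1}^d\Big(1-\sup_{|A|\le N_0}\mu_j(A)\Big),
\]
where $|A|$ denotes cardinality. Since the supports are infinite, $\kappa>0$.

\begin{lem}\label{lem:polystable}
If the $\mu_j$ have no atoms, or if $\mu(\{t\mid p(t)=\lambda\})<\kappa/(dN_0)$, then $V(\lambda)$ is stable.
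\end{lem}
\begin{proof}
We use the coordinates $(\phi,\sigma)$ on $W_j$, so that $\cG_0=\{(H'\sigma,\sigma)\}$. For real $t_j$, let $\cG_j(t_j)$ be the graph of $V_j$ at $t_j$. It consists of the pairs $(\phi,Q_j^*\chi)$ with $\chi=t_j\epsilon_j(H_{jj}\chi+Q_j\phi)$. Fix $E=\bigoplus E_j$ other than $0$ and $\bigoplus W_j$, and put
\[
\nu_j(t_j)=\dim(\cG_j(t_j)\cap E_j),\qquad\nu(t)=m_0(E)+\sum_j\nu_j(t_j)-\dim E.
\]
We must show that $\int\nu\,d\mu<0$. The number $\nu_j(t_j)$ is the nullity of a linear pencil in which only $k_j\le N_0$ rows depend on $t_j$. So it equals its minimum over $\R$ except at $N_0$ points or fewer.

We claim that $\min\nu\le-1$. Suppose that $\nu\ge0$ everywhere. The space $\bigoplus\cG_j(0)=\{\sigma=0\}$ is transversal to $\cG_0$. Hence $\nu(0)=0$, each $\nu_j$ is minimal at $0$, and
\[
E=(E\cap\{\sigma=0\})\oplus(E\cap\cG_0).
\]
If $(\phi,\sigma)\in E_j$, it follows that $(H'\sigma,\sigma)\in E$. The diagonal blocks of $H'$ vanish, so $(0,\sigma)\in E_j$ and $(H'_{ij}\sigma,0)\in E_i$. Thus $E_j=E_j'\oplus E_j''$ with $E_j',E_j''\subset\C^{n_j}$ and $H'_{ij}E_j''\subset E_i'$.

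For small $t_j$, the space $\cG_j(t_j)$ is the graph of $\sum_{l\ge0}t_j^{l+1}Q_j^*(\epsilon_jH_{jj})^l\epsilon_jQ_j$. Since $\nu_j(t_j)\ge\nu_j(0)=\dim E_j'$, this map sends $E_j'$ into $E_j''$. Therefore the spaces
\[
\Pi_j=\sum_{l\ge0}(\epsilon_jH_{jj})^l\epsilon_jQ_jE_j'
\]
satisfy $Q_j^*\Pi_j\subset E_j''$. For $i\ne j$ we get $\epsilon_iH_{ij}\Pi_j\subset\epsilon_iQ_iH'_{ij}E_j''\subset\Pi_i$. So $(*)$ applies to $\Pi=\bigoplus\Pi_j$. If $\Pi=0$, then all $E_j'$ vanish, so $H'E_j''=0$ and $E=0$. If $\Pi$ is the whole space, then $E_j''=\C^{n_j}$ for all $j$, and so $E_j'\supset\sum_i\ran H'_{ji}=\C^{n_j}$. Both cases were excluded, which proves the claim.

Thus $\nu\le-1$ on a set of $\mu$-measure at least $\kappa$, and this set has full measure if there are no atoms. Moreover, $\nu(t)\le\dim(\cG_0\cap\bigoplus\cG_j(t_j))\le dN_0$. If $p(t)\ne\lambda$, then $1-V_0\widehat V$ is invertible at $t$, so this intersection is zero. Hence $\int\nu\,d\mu\le-\kappa+dN_0\,\mu(\{p=\lambda\})$.
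\end{proof}

\begin{thm}\label{thm:poly}
Theorem B holds.
\end{thm}
\begin{proof}
Assume first that $p$ is not composite. By the free Bertini theorem \cite[Theorem 3.2]{Vol}, $p-\lambda$ is a product of two nonconstant polynomials for only finitely many $\lambda$. Let $\Sigma$ consist of the real numbers among these and of $p(0)$. If some $\mu_j$ has an atom, we add the finitely many $\lambda$ with $\mu(\{p=\lambda\})\ge\kappa/(dN_0)$.

Fix a real $\lambda\notin\Sigma$ and construct $V(z)$ as above. By Lemma \ref{lem:polystable}, $V(\lambda')$ is stable for all $\lambda'$ in an open interval $I$ around $\lambda$. For $\im z>0$, the operator $R_1(V(z))$ is the norm limit of $R_1(sV(z))$ as $s\uparrow1$. By Theorem \ref{thm:sub}(i) and \eqref{eq:G}, $G(z)$ has an unrestricted limit at every $\lambda'\in I$. So $G$ extends continuously to $I$. By Stieltjes inversion, the law of $p(y)$ has the continuous density $\rho=-\frac1\pi\im G$ on $I$.

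Let $T=(S_j,S_j')_j$ be the Wolff point of $V(\lambda')$. Put $\delta=\|1-T^*T\|$, $R=(1-S_1V_1)^{-1}$, $\alpha_1=RS_1\gamma_1$ and $\beta_1=V_1\alpha_1+\gamma_1$. Then $\alpha_1,\beta_1\in\C^{n_1}\otimes L^2(\mu_1)$ and $\alpha_1=S_1\beta_1$. By \eqref{eq:G}, $G(\lambda')=\tau(\gamma_0+\gamma_2\alpha_1)$. Integrating \eqref{eq:energy} with $e=1$ gives
\begin{equation}\label{eq:density}
4\pi\rho(\lambda')=\int\langle(1-S_1^*S_1)\beta_1,\beta_1\rangle\,d\mu_1.
\end{equation}

Suppose that $\rho(\lambda')>0$. By \eqref{eq:density}, $T$ is not unitary, so it is strict. By Theorem \ref{thm:sub}(ii) and \eqref{eq:G}, $G$ continues holomorphically across $\lambda'$. Hence $\rho$ is real analytic there. After shrinking $I$, Theorem \ref{thm:sub}(iii), \eqref{eq:G} and \eqref{eq:density} give
\[
|\rho'(\lambda')|\le K\delta^{-2},\qquad\rho(\lambda')\le K\delta,
\]
with $K$ independent of $\lambda'\in I$. So $|(\rho^3)'|\le3K^3$ on $I\cap\{\rho>0\}$. Since $\rho$ is continuous, $\rho^3$ is Lipschitz on $I$. This proves (i) and (ii) for $p$.

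Now let $p$ be arbitrary. By Bergman's theorem \cite{Be}, the centralizer of $p$ in $F$ is $\C[q]$ for some $q$. It is closed under the involution, so we may take $q$ selfadjoint. Then $p=h(q)$ with $h$ real, and at least two variables occur in $q$. Moreover, $q$ is not composite, since $q=h_1(q_1)$ implies $q_1\in\C[q]$. Let $\Sigma$ consist of the real critical values of $h$ and the image under $h$ of the exceptional set of $q$. Away from the critical values, the Cauchy transforms and densities are related by
\[
G_p(z)=\sum_{h(\zeta)=z}\frac{G_q(\zeta)}{h'(\zeta)},\qquad\rho_p(\lambda)=\sum_{\zeta\in\R,\ h(\zeta)=\lambda}\frac{\rho_q(\zeta)}{|h'(\zeta)|}.
\]
Near a real $\lambda\notin\Sigma$, each branch of $h^{-1}$ is holomorphic and maps the upper half-plane into the upper or the lower half-plane. Hence (i) for $p$ follows from (i) for $q$.
\end{proof}

\begin{rem}\label{rem:sharp}
Let $y_1$ be a standard semicircular variable. Let $y_2$ be invertible, with a symmetric atomless law and $\tau(y_2^{-2})=1$. By the formulas of \cite{Bi}, the density of $y_1+y_2$ vanishes at $0$ like $|\lambda|^{1/3}$. Adding a constant to $y_2$ moves this point out of $\Sigma=\{0\}$. So the exponent cannot be improved.

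If $y_2$ has finite spectrum and minimal polynomial $h$, then $x_1+h(x_2)$ evaluates to $y_1$, whose law is arbitrary. So the hypothesis on the spectra is needed. Finally, for composite $p$, one term in the formula for $\rho_p$ may have an edge where another is positive. In that case analyticity holds term by term, but it may fail for the sum.
\end{rem}

\begin{question}
Our method gives no information at the points of $\Sigma$. Is the density bounded near each of them by a negative power of the distance, with an exponent smaller than one, when the laws of the $y_j$ have H\"older continuous distribution functions?
\end{question}

\end{document}
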